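\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\cE{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\cX{\mathcal{X}}
\def\NNN{\mathscr{N}}
\def\HHH{\mathscr{H}}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\osc{\operatorname{osc}}
\def\avg{\operatorname{Avg}}

\begin{document}

\title[Nonlinear approximation on arbitrary compact sets]
{Nonlinear approximation from shifts of the Newtonian and Cauchy kernels
on arbitrary compact sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniform approximation by sums of $n$ shifts of the Newtonian kernel in $\RR^d$,
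or of the Cauchy kernel in the plane, on an arbitrary compact set $K$.
A Jackson estimate in terms of Besov spaces on $K$ is established, with a constant independent of $K$.
In the plane we prove the matching Bernstein estimate.
This characterizes the power rates of uniform rational approximation on every compact set,
and extends the theory of Peller, Semmes, and Pekarskii for the disc.
In higher dimensions the same characterization holds on sets with the measure density property,
provided that large coefficients are counted with a logarithmic weight.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

Sums of point sources are the simplest solutions of the Laplace and Cauchy--Riemann equations.
The purpose of this article is to determine how fast such sums can converge,
uniformly on a compact set $K\subset\RR^d$ on which no regularity is imposed.

To fix the setting, let
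\[
\Gamma(x):=|x|^{2-d}\quad\hbox{if } d\ge3,
\qquad
\Gamma(z):=1/z\quad\hbox{if } d=2,\ \ \RR^2=\CC .
\]
Up to a factor, the second kernel is the complex gradient of the logarithmic one.
Denote by $\NNN_n$ the set of functions
$a_0+\sum_{j=1}^n a_j\Gamma(\cdot-y_j)$ with $a_j\in\CC$ and $y_j\notin K$, and put
\[
E_n(f):=\inf_{G\in\NNN_n}\|f-G\|,\qquad \|f\|:=\max_K|f| .
\]
If $d=2$, then $\NNN_n$ is dense in the set of rational functions of degree $\le n$ with poles off $K$.
Hence $E_n(f)$ is then the classical error of best uniform rational approximation.

The model for this subject is the disc.
There Peller \cite{Pel1}, Semmes \cite{Se}, and Pekarskii \cite{Pek1} showed that Besov spaces describe
rational approximation in BMO.
Pekarskii \cite{Pek2} obtained the description in the uniform norm, for rates $n^{-\alpha}$ with $\alpha>1$,
on the disc, the circle, and an interval.
The extensions known to us \cite{Pel2,Dy1,Dy2,Pek3} concern Lipschitz domains, Lavrent'ev curves, or area integral norms.
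For the Newtonian kernel, Ivanov and Petrushev proved Jackson estimates on the ball,
in Hardy spaces \cite{IP2} and in BMO \cite{IP3}.
Their frames are built from kernels specific to the ball \cite{IP1}, and they do not treat the uniform norm.
They conjectured a Bernstein inequality, with the aim of characterizing the rates of approximation.

We attach to every compact set $K$ a scale of Besov spaces $B_\tau(K)$, $0<\tau\le1$,
defined through local approximation by harmonic (for $d=2$, holomorphic) polynomials.
On the ball these are the spaces $B^{s\tau}_\tau(\HHH)$, $s=(d-1)/\tau$, of \cite{IP3}.
Our first result (Theorem~\ref{thm:J}) is that in every dimension and for every $K$
\begin{equation}\label{J}
E_n(f)\le cn^{-1/\tau}\|f\|_{B_\tau(K)} .
\end{equation}
The second (Theorem~\ref{thm:B}) is that for every $K\subset\CC$ and every rational function $G$ of degree $\le n$
with poles off $K$
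\begin{equation}\label{B}
\|G\|_{B_\tau(K)}\le cn^{1/\tau}\|G\| .
\end{equation}
The constants do not depend on $K$.
These estimates lead to the principal result of the article (Theorem~\ref{thm:main}):
\emph{for every compact set $K\subset\CC$ and $0<\tau<1$,}
\begin{equation}\label{char}
\sum_{n\ge1}E_n(f)^\tau<\infty\quad\Longleftrightarrow\quad f\in B_\tau(K).
\end{equation}
\emph{Moreover, for $\alpha>1$ one has $E_n(f)=O(n^{-\alpha})$ if and only if, on $K$,}
\begin{equation}\label{wolff}
f(z)=\sum_{j\ge1}\frac{a_j}{z-y_j}\qquad\hbox{with}\qquad |a_j|\le Cj^{-\alpha}\dist(y_j,K).
\end{equation}
Note that the partial sums of \eqref{wolff} only give the rate $n^{1-\alpha}$.
If $K$ is connected, the norm of $B_\tau(K)$ is an explicit sum of mean oscillations (Proposition~\ref{prop:osc}).
We are not aware of earlier versions of \eqref{J}--\eqref{wolff} for general compact sets.

For $d\ge3$ the inequality \eqref{B} cannot hold as it stands (Remark~\ref{rem:neg}).
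Nielsen \cite{N} found a similar failure for Gaussian and rational kernels.
We show that \eqref{B} and \eqref{char} are restored on all sets with the measure density property,
if each term is counted with a power of the logarithm of its relative size (Theorem~\ref{thm:N}).

The main difficulty is that a general $K$ offers neither a conformal map nor a boundary on which to build frames.
We work instead with series of the type \eqref{wolff}, which go back to Wolff \cite{W}
and, on symmetric domains, to the atomic decompositions of Coifman and Rochberg \cite{CR}.
For \eqref{J} we combine the dyadic rings of Cohen, DeVore, Petrushev, and Xu \cite{CDPX}
(see also \cite{DPY}) with Carath\'eodory's theorem.
For \eqref{B} we use a pseudoanalytic extension, as Dyn'kin \cite{Dy1} did on the disc.
We cut along the level sets of $G$ itself, and estimate the result on the Riemann surface of $G^{-1}$
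by the theorems of Koebe and Riemann--Hurwitz.

\medskip\noindent
{\em Open problems.}
For $d\ge3$ we do not characterize the rates of the unweighted errors $E_n(f)$.
For $d=2$ and $\alpha\le1$ our description is by interpolation spaces, and an explicit one would be desirable.

\smallskip\noindent
{\em Outline.}
Section~\ref{s2} collects notation and two lemmas on dyadic rings.
In Section~\ref{s3} we define the spaces $B_\tau(K)$ and expand their elements in shifts of $\Gamma$.
Section~\ref{s4} contains the main results and their proofs.

\smallskip\noindent
{\em Notation.}
The letter $c$ denotes positive constants that may change from line to line.
Unless stated otherwise they depend only on $d$ and on numerical parameters such as $\tau,m,\alpha,q$, and not on $K$.
We write $a\sim b$ if $a/c\le b\le ca$.

\section{Background and technical ground work}\label{s2}

\subsection{The kernels}

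Let $L:=\pi^{-1}\bar\partial$ and $\kappa:=1$ if $d=2$.
Let $L:=-c_d\Delta$ and $\kappa:=d-2$ if $d\ge3$, where $c_d$ makes $L\Gamma$ the unit mass at $0$.
Then $L$ has order $d-\kappa$, $|\nabla^i\Gamma(x)|\le c|x|^{-\kappa-i}$, and $F=\Gamma*LF$ for $F\in C_c^\infty(\RR^d)$.

The problem is invariant under dilations and trivial for a single point, so we assume that $\diam K=1$.
Set
\[
\rho(y):=\dist(y,K),\qquad \Gamma_y:=\rho(y)^\kappa\,\Gamma(\cdot-y),\quad y\notin K .
\]
Thus $\|\Gamma_y\|=1$.
Throughout, $0<\tau\le1$ and $m>d/\tau$ is an integer.
We denote by $\cP$ the space of polynomials of degree $<m$ annihilated by $L$.
Taylor polynomials are always of degree $<m$; those of a solution of $LU=0$ belong to $\cP$.
The total variation of a measure $\mu$ is denoted by $\|\mu\|_1$.

\subsection{Nets and partitions of unity}

Let $r_k:=8^{-k}$, $k\ge0$, and let $\cX_k$ be a maximal subset of $K$ whose points have mutual distances $>r_k$.
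Then $\cX_0$ consists of one point $\xi_0$.
We use the disjoint union $\cX$ of the sets $\cX_k$ as an index set.
For $\xi\in\cX_k$ put $r_\xi:=r_k$ and $B_\xi:=B(\xi,4r_k)$.

Each $\eta\in\cX_{k+1}$ is assigned a \emph{parent} $\xi\in\cX_k$ with $|\xi-\eta|\le r_k$.
A node has at most $17^d$ children and at most $c8^{ld}$ descendants in the $l$th generation.
We call $\xi,\eta$ \emph{neighbors} if their levels differ by at most one and $B_\xi\cap B_\eta\ne\emptyset$.
A node has at most $c$ neighbors, itself included. By the triangle inequality,
\begin{equation}\label{grand}
B(\eta,8r_\eta)\subset B_\zeta\quad\hbox{if $\eta$ is a neighbor of $\xi$ and $\zeta$ is the grandparent of $\xi$.}
\end{equation}

Fix $\phi_\xi\in C_c^\infty(B_\xi)$, $\phi_\xi\ge0$, with $\sum_{\xi\in\cX_k}\phi_\xi=1$ near $\{\rho\le2r_k\}$.
Fix also $\chi_k\in C_c^\infty(\{\rho<2r_k\})$ with $\chi_k=1$ on $\{\rho\le r_k\}$.
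These functions are chosen so that their derivatives of order $i\le2$ are bounded by $cr_k^{-i}$.

\subsection{Dyadic rings}

Let $Q_0$ be a half-open cube.
A \emph{ring} is a dyadic subcube $Q$ of $Q_0$, or a difference $Q\setminus Q'$ of two such cubes with $Q'\subsetneq Q$.
The first lemma is a version of the partition lemma of \cite{CDPX}.

\begin{lem}\label{lem:ring1}
Let $h\ge0$ and $\int_{Q_0}h\le nt$, $n\ge1$.
Then $Q_0$ can be partitioned into at most $cn$ rings $R$ with $\int_Rh\le2^{d+1}t$.
\end{lem}

\begin{proof}
Call a dyadic cube heavy if the integral of $h$ over it exceeds $t$. We may assume that $Q_0$ is heavy.
The heavy cubes form a finite tree with fewer than $n$ leaves,
so fewer than $n$ of them have two or more heavy children.
Mark the cubes of these two kinds.
The marked cubes have at most $2^{d+1}n$ children that are not heavy, and we include these in the partition.

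The unmarked heavy cubes form at most $2n$ chains.
Such a cube $Q$ has exactly one heavy child $Q'$, and the integral over the layer $Q\setminus Q'$ is at most $2^dt$.
Along each chain join consecutive layers, starting a new group as soon as the integral exceeds $t$.
Each group is a ring with integral at most $2^{d+1}t$, and all but one in each chain have integral $>t$.
So there are at most $3n$ groups, and they complete the partition.
\end{proof}

\begin{lem}\label{lem:ring2}
For each ring $R$ there is a linear map $\Pi_R$ from $C^\infty(\RR^d)$ to the polynomials of degree $<d$ such that
$\sup_R|F-\Pi_RF|\le c\int_R|\nabla^dF|$.
\end{lem}

\begin{proof}
Let $D$ be a union of at most $4^d$ congruent cubes, connected through common faces.
Let $P$ be the $L^2(D)$-projection of $F$ onto the polynomials of degree $<d$.
The embedding $W^{d,1}\subset L^\infty$ and the Poincar\'e inequality, applied on pairs of adjacent cubes, give
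\begin{equation}\label{sob}
\sup_D|F-P|\le c\int_D|\nabla^dF| .
\end{equation}
Both sides are invariant under dilations. This settles the case of a cube.

Let $R=Q^0\setminus Q^l$, where $Q^{i+1}$ is a child of $Q^i$.
Let $P_i$ be the projection for $D_i:=Q^i\setminus Q^{\min\{i+2,l\}}$, $0\le i<l$.
Since $D_i\cap D_{i+1}$ contains a child of $Q^{i+1}$, \eqref{sob} implies
$\sup_{Q^{i+1}}|P_i-P_{i+1}|\le c\int_{D_i\cup D_{i+1}}|\nabla^dF|$.
On $Q^i\setminus Q^{i+1}$ write $F-P_0=F-P_i+\sum_{j<i}(P_{j+1}-P_j)$.
Each point of $R$ lies in at most two of the sets $D_j$, so $\Pi_RF:=P_0$ has the required property.
\end{proof}

\section{Besov spaces on compact sets}\label{s3}

\subsection{Definition of the spaces $B_\tau(K)$}

The definition follows the pattern of Whitney jets and of the spaces of Jonsson and Wallin \cite{JW},
except that the polynomials must solve $LP=0$.

\begin{defn}\label{def:B}
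A \emph{jet} of $f\in C(K)$ is a family $\{P_\xi\}_{\xi\in\cX}\subset\cP$ such that
\[
\max_{\xi\in\cX_k}\ \sup_{K\cap B_\xi}|f-P_\xi|\to0\quad\hbox{as } k\to\infty .
\]
Let $e_\xi$ be the maximum of $\sup_{B_\xi}|P_\xi-P_\eta|$ over the neighbors $\eta$ of $\xi$;
for $\xi=\xi_0$ we add $\sup_{B_{\xi_0}}|P_{\xi_0}|$ to it.
The space $B_\tau(K)$ consists of all $f\in C(K)$ for which
\[
\|f\|_{B_\tau(K)}:=\inf\Big(\sum_{\xi\in\cX}e_\xi^\tau\Big)^{1/\tau}<\infty ,
\]
the infimum being over all jets of $f$.
\end{defn}

Put $S_k:=\sum_{\xi\in\cX_k}\phi_\xi P_\xi$.
On $K$ we have $|S_{k+1}-S_k|\le\max_{\xi\in\cX_k}e_\xi$.
Hence every family with $\sum e_\xi<\infty$ is a jet of the uniform limit of the $S_k$.

\subsection{Expansion in shifts of the kernel}

\begin{thm}\label{thm:W}
A function $f$ belongs to $B_\tau(K)$ if and only if
\begin{equation}\label{series}
f=\sum_{j\ge1}\lambda_j\Gamma_{y_j}\quad\hbox{on } K,\qquad y_j\notin K,
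\end{equation}
with $\lambda\in\ell^\tau$, and $\|f\|_{B_\tau(K)}\sim\inf\|\lambda\|_{\ell^\tau}$.
Moreover, a jet of $f$ with $e\in\ell^\tau$ yields a series \eqref{series} for which
$\|\lambda\|_{\ell^\tau}\le c\|e\|_{\ell^\tau}$ and $\|\lambda\|_{\ell^\infty}\le c\|e\|_{\ell^\infty}$.
\end{thm}

In particular, $B_\tau(K)$ does not depend on $m$ or on the nets. We first discretize a single potential.

\begin{lem}\label{lem:disc}
Let $\mu$ be a complex measure carried by a set of diameter $\le At$ on which $\rho\ge t$.
Then $\Gamma*\mu$ has an expansion \eqref{series} with
$\|\lambda\|_{\ell^\infty}\le\|\lambda\|_{\ell^\tau}\le c(d,A,\tau)\,t^{-\kappa}\|\mu\|_1$.
\end{lem}

\begin{proof}
After splitting $\mu$ into boundedly many parts and rescaling, we may assume that
$\|\mu\|_1=1$, that $\mu$ is carried by $\{|x|\le1\}$, and that $K$ does not meet $B(0,4)$.
Put $h_i:=2-1/i$ and $\mu_1:=\mu$.

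Suppose that $\mu_i$ is carried by $\{|x|\le h_i\}$.
Partition this ball into at most $c\eps^{-d}$ sets of diameter $\le\eps$,
and move the mass of each set to one of its points. Call the resulting measure $\nu_i$.
Let $V:=\Gamma*(\mu_i-\nu_i)$.
Let $\chi$ be a smooth function that vanishes for $|x|\le(h_i+h_{i+1})/2$ and equals $1$ for $|x|\ge h_{i+1}$,
with derivatives of order $\le2$ bounded by $ci^4$.
On the support of $\chi$ we have $|V|+|\nabla V|\le c\eps i^{2\kappa+4}\|\mu_i\|_1$.
Hence $\mu_{i+1}:=L(\chi V)\,dx$ is carried by $\{|x|\le h_{i+1}\}$, and
$\|\mu_{i+1}\|_1\le\|\mu_i\|_1/2$ if $\eps$ is a small multiple of $i^{-2\kappa-8}$.
By Liouville's theorem $\chi V=\Gamma*\mu_{i+1}$.
So $\Gamma*\mu_i=\Gamma*\nu_i+\Gamma*\mu_{i+1}$ on $K$.

It follows that $\Gamma*\mu=\sum_i\Gamma*\nu_i$ on $K$.
Here $\|\nu_i\|_1\le2^{1-i}$, and $\nu_i$ has at most $ci^{c}$ atoms, all at distance $\ge2$ from $K$.
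Since $\sum_ii^c2^{-i\tau}<\infty$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:W}]
(a) Let $\{P_\xi\}$ be a jet of $f$ with $e\in\ell^\tau$. Put $S_{-1}:=0$ and
\[
F_N:=\sum_{k=0}^N\chi_k(S_k-S_{k-1})\in C_c^\infty(\RR^d).
\]
Let $\Sigma_k:=\{2r_{k+1}<\rho\le2r_k\}$ for $k<N$, and $\Sigma_N:=\{\rho\le2r_N\}$.
Near $\Sigma_k$ we have $F_N=(1-\chi_k)S_{k-1}+\chi_kS_k$.
Thus on $\Sigma_k\cap B_\xi$, $\xi\in\cX_k$, the function $F_N-P_\xi$ is a sum of boundedly many terms.
Each is a product of cut-off functions of scale $r_k$ and a difference $P_\eta-P_\xi$ with a neighbor $\eta$
(or $P_{\xi_0}$, if $k=0$). As $LP_\xi=0$,
\begin{equation}\label{LF}
|LF_N|\le ce_\xi r_k^{\kappa-d}\quad\hbox{on }\Sigma_k\cap B_\xi .
\end{equation}
For $k<N$, the restriction of $LF_N\,dx$ to $\Sigma_k$ does not depend on $N$.
Split it into measures $\mu_\xi$ carried by $\Sigma_k\cap B_\xi$, $\xi\in\cX_k$.
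Then $\|\mu_\xi\|_1\le ce_\xi r_\xi^\kappa$.
By \eqref{LF}, the potential of the part on $\Sigma_N$ is bounded by $c\sum_{\xi\in\cX_N}e_\xi$, which tends to $0$.
On $K$ we have $\Gamma*LF_N=F_N=S_N\to f$.
Therefore $f=\sum_\xi\Gamma*\mu_\xi$ on $K$.
Lemma~\ref{lem:disc}, applied to each term, gives \eqref{series} with both bounds.

(b) Fix $y\notin K$.
Let $P_\xi$ be the Taylor polynomial of $\Gamma_y$ at $\xi$ if $|y-\xi|\ge8r_\xi$, and $P_\xi:=0$ otherwise.
This is a jet of $\Gamma_y$, and $|P_\xi|\le c$ on $B_\xi$.
With $\ell:=r_\xi+|y-\xi|\ge\rho(y)$ we have, for $\xi\ne\xi_0$,
\begin{equation}\label{atom}
e_\xi\le c\,(\rho(y)/\ell)^\kappa\,(r_\xi/\ell)^m .
\end{equation}
Indeed, if $|y-\xi|\ge200r_\xi$, this is the estimate of the Taylor remainders.
Otherwise $\ell\sim r_\xi$, and each neighboring polynomial is bounded on $B_\xi$ by $c(\rho(y)/r_\xi)^\kappa$.
At most $c(\ell/r_k)^d$ nodes of level $k$ have $\ell$ in a given dyadic interval.
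Since $m\tau>d$, summation of \eqref{atom} first over $k$ and then over these intervals gives $\sum e_\xi^\tau\le c$.

For a series \eqref{series}, add the jets of its terms.
The sum is a jet of $f$ by dominated convergence, and $\sum e_\xi^\tau\le c\sum|\lambda_j|^\tau$ because $\tau\le1$.
\end{proof}

\subsection{Explicit norms}

We call $K$ \emph{thick} if it has the measure density property
\begin{equation}\label{thick}
|K\cap B(x,r)|\ge c_0r^d,\qquad x\in K,\ 0<r\le1 .
\end{equation}
The closure of a bounded Lipschitz domain is thick; note that \eqref{thick} asks nothing of the complement.
The set $K$ is \emph{uniformly perfect} if it meets $\{c_0r\le|z-x|\le r\}$ for all such $x$ and $r$.
Every continuum is uniformly perfect, and every compact set supports a doubling measure \cite{VK}.

\begin{prop}\label{prop:osc}
Let $K\subset\CC$ be uniformly perfect and $\omega$ a doubling measure with support $K$,
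or let $K\subset\RR^d$ be thick and $\omega$ the Lebesgue measure on $K$.
Denote by $\avg_B$ the $\omega$-average over $B$, and put $\osc_\xi f:=\min_{P\in\cP}\avg_{B_\xi}|f-P|$.
Then for $f\in C(K)$
\[
\|f\|_{B_\tau(K)}^\tau\sim(\avg_K|f|)^\tau+\sum_{\xi\in\cX}(\osc_\xi f)^\tau ,
\]
with constants depending also on $c_0$ and on the doubling constant.
\end{prop}

\begin{proof}
In both cases there is $\gamma>0$ such that, for $x\in K$, $t<r\le1$, and $P\in\cP$,
\begin{equation}\label{remez}
\omega(B(x,t))\le c(t/r)^\gamma\omega(B(x,r)),\qquad \sup_{B_\xi}|P|\le c\avg_{B_\xi}|P| .
\end{equation}
The first inequality is the standard reverse doubling property.
For thick sets the second is the Remez inequality.
In the other case $B_\xi$ contains $m$ balls of measure $\sim\omega(B_\xi)$ at mutual distances $\sim r_\xi$.
Each contains a point where $|P|\le c\avg_{B_\xi}|P|$, and we apply the Lagrange formula.

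Let $P_\xi$ attain $\osc_\xi f$. By \eqref{remez} and the uniform continuity of $f$, this is a jet of $f$.
Let $\zeta$ be the grandparent of $\xi$, or $\xi_0$ if there is none.
For a neighbor $\eta$ of $\xi$, \eqref{grand} and \eqref{remez} give
$\sup_{B_\xi}|P_\eta-P_\zeta|\le c(\osc_\eta f+\osc_\zeta f)$.
Also $\sup_{B_{\xi_0}}|P_{\xi_0}|\le c\avg_K|f|$. This bounds $\|f\|_{B_\tau(K)}$ from above.

By Theorem~\ref{thm:W}, it suffices to prove the converse for $f=\Gamma_y$.
If $|y-\xi|\ge8r_\xi$, then $\osc_\xi\Gamma_y$ is at most the right-hand side of \eqref{atom}.
The other nodes satisfy $r_\xi>\rho(y)/8$, and there are at most $c$ of them on each level.
For these, split the integral at the distance $(\rho(y)r_\xi)^{1/2}$ from a point of $K$ nearest to $y$.
By \eqref{remez}, $\avg_{B_\xi}|\Gamma_y|\le c(\rho(y)/r_\xi)^{\min\{\gamma,\kappa\}/2}$, which is summable to the power $\tau$.
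\end{proof}

For an interval or a circle with arc length, this is a classical norm of the Besov space $B^{1/\tau}_{\tau,\tau}$.

\begin{rem}\label{rem:ball}\rm
Let $K$ be a ball centered at $0$, $d\ge3$, and let $\delta$ be the distance to $\partial K$.
The space $B^{s\tau}_\tau(\HHH)$, $s=(d-1)/\tau$, has the equivalent quasi-norm (see \cite{GKU,Do})
\begin{equation}\label{ballnorm}
\sum_{i<m}|\nabla^iU(0)|+\Big(\int_K(\delta^m|\nabla^mU|)^\tau\delta^{-d}\,dx\Big)^{1/\tau}.
\end{equation}
It coincides with $B_\tau(K)$.
Indeed, \eqref{ballnorm} is bounded for $U=\Gamma_y$, because $\delta(x)\le|x-y|$ and $m\tau>d$.
Conversely, let $P_\xi$ be the Taylor polynomial of $U$ at $x_\xi:=(1-r_\xi)\xi$.
If $x_\xi$ lies in a Whitney cube $W$ of side $\ell$, then $r_\xi\le c\ell$.
Moreover, for $\xi\ne\xi_0$, $e_\xi\le cr_\xi^m\sup|\nabla^mU|$, with the supremum over boundedly many Whitney cubes near $W$.
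There are at most $c(\ell/r_k)^d$ such nodes of level $k$.
Summation and the sub-mean value inequality for $|\nabla^mU|^\tau$ bound $\|e\|_{\ell^\tau}$ by a multiple of \eqref{ballnorm}.
\end{rem}

\section{Nonlinear approximation in the uniform norm}\label{s4}

\subsection{Main results}

\begin{thm}[Jackson estimate]\label{thm:J}
Let $K\subset\RR^d$, $d\ge2$, be any compact set and $0<\tau\le1$. If $f\in B_\tau(K)$, then
\[
E_n(f)\le cn^{-1/\tau}\|f\|_{B_\tau(K)},\quad n\ge1 .
\]
\end{thm}

By Remark~\ref{rem:ball}, the estimate of \cite{IP3} therefore holds in the uniform norm when $s\ge d-1\ge2$.

\begin{thm}[Bernstein estimate]\label{thm:B}
Let $K\subset\CC$ be any compact set and $0<\tau\le1$.
Every rational function $G$ of degree $\le n$, $n\ge1$, with poles off $K$ has an expansion \eqref{series} with
\[
\|\lambda\|_{\ell^\infty}\le c\|G\|,\qquad\|\lambda\|_{\ell^\tau}\le cn^{1/\tau}\|G\| .
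\]
In particular, $\|G\|_{B_\tau(K)}\le cn^{1/\tau}\|G\|$.
\end{thm}

For a nonincreasing sequence $a$ put $\|a\|_{\alpha,q}:=\|\{n^{\alpha-1/q}a_n\}_{n\ge1}\|_{\ell^q}$.
The approximation space $A^\alpha_q(K)$ is defined by the quasi-norm $\|f\|+\|\{E_n(f)\}\|_{\alpha,q}$.
We write $\lambda^*$ for the nonincreasing rearrangement of $|\lambda|$,
and $R(K)$ for the closure in $C(K)$ of the rational functions with poles off $K$.

\begin{thm}\label{thm:main}
Let $K\subset\CC$ be any compact set and $0<q\le\infty$.

$(a)$ For $\alpha>1$, $f\in A^\alpha_q(K)$ if and only if $f$ has an expansion \eqref{series} with $\|\lambda^*\|_{\alpha,q}<\infty$,
and $\|f\|_{A^\alpha_q(K)}\sim\inf\|\lambda^*\|_{\alpha,q}$.

$(b)$ For $0<\tau<1$ and $f\in C(K)$,
\[
\|f\|^\tau+\sum_{n\ge1}E_n(f)^\tau\sim\|f\|_{B_\tau(K)}^\tau .
\]

$(c)$ For $0<\tau\le1$ and $0<\alpha<1/\tau$, $A^\alpha_q(K)=(R(K),B_\tau(K))_{\alpha\tau,q}$.

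\noindent
The constants of equivalence do not depend on $K$.
\end{thm}

The proof of Theorem~\ref{thm:B} also gives a bound of Kreiss type.
For polynomials and sets with connected complement, compare Toh and Trefethen \cite{TT}.

\begin{cor}\label{cor:K}
Let $T$ be a bounded operator on a Banach space with spectrum in $K\subset\CC$,
and let $\|(T-y)^{-1}\|\le M/\dist(y,K)$ for $y\notin K$.
Then $\|G(T)\|\le cMn\|G\|$ for all $G$ as in Theorem~\ref{thm:B}, with an absolute constant $c$.
\end{cor}

We turn to the converse estimate for $d\ge3$. Fix $\beta\ge1$.
For a finite sum $G=a_0+\sum_jb_j\Gamma_{y_j}$ and $\eps>0$ put
\[
N(G,\eps):=\sum_j\ln^\beta(e+|b_j|/\eps).
\]
A term of size $O(\eps)$ is thus counted $O(1)$ times,
and a larger one is counted with a power of the number of digits needed to store it to accuracy $\eps$.
Define
\[
\cE_n(f):=\inf\{\eps>0:\ \|f-G\|\le\eps\hbox{ and }N(G,\eps)\le n\hbox{ for some }G\}\ \ge\ E_n(f).
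\]

\begin{thm}\label{thm:N}
Let $d\ge3$ and let $K$ be thick.
There is $\beta_0=\beta_0(d,c_0)$ such that the following holds for $\beta\ge\beta_0$,
with constants depending also on $c_0$ and $\beta$.

$(a)$ If $\|G\|\le\eps$, then $G$ has an expansion \eqref{series} with
\[
\|\lambda\|_{\ell^\infty}\le c\eps,\qquad\|\lambda\|_{\ell^\tau}\le c\,(1+N(G,\eps))^{1/\tau}\eps .
\]

$(b)$ Parts $(a)$ and $(b)$ of Theorem~\ref{thm:main} hold with $\cE_n$ in place of $E_n$.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:J}}

The key step is the case $\tau=1$.

\begin{prop}\label{prop:1n}
Let $f$ be given by \eqref{series} with $\Lambda:=\sum|\lambda_j|<\infty$.
For each $n\ge1$ there is a sum $G=\sum b_j\Gamma_{y_j}$ with at most $n$ nonzero terms such that
\[
\|f-G\|\le c\Lambda/n,\qquad\sum|b_j|\le2\Lambda .
\]
\end{prop}

\begin{proof}
Discard a small tail and split the coefficients into four parts of constant argument.
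We may then assume that the sum is finite, $\lambda_j\ge0$, and $\Lambda=1$.
It suffices to use $cn$ terms, since for bounded $n$ we can take $G=0$.

Fix $\Psi\in C^\infty(\RR^d)$ equal to $\Gamma$ for $|x|\ge1$, and put $\Psi_j(x):=\Psi((x-y_j)/\rho(y_j))$.
Then $\Psi_j=\Gamma_{y_j}$ on $K$, and
\[
\int_{\RR^d}|\nabla^d\Psi_j|=\int_{\RR^d}|\nabla^d\Psi|<\infty .
\]
Apply Lemma~\ref{lem:ring1} to $h:=\sum\lambda_j|\nabla^d\Psi_j|$ on a cube $Q_0\supset K$.
We obtain at most $cn$ rings $R$ with $\int_Rh\le c/n$.

Let $v_j$ be the real vector that lists, for all these rings, the number $\int_R|\nabla^d\Psi_j|$
and the real and imaginary parts of the coefficients of $\Pi_R\Psi_j$.
Its dimension is at most $cn$.
By Carath\'eodory's theorem, $\sum\lambda_jv_j=\sum b_jv_j$ for a convex combination with at most $cn+1$ nonzero $b_j$.
The function $F:=\sum(\lambda_j-b_j)\Psi_j$ then satisfies
\[
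\Pi_RF=0,\qquad\int_R|\nabla^dF|\le2\int_Rh\le c/n
\]
for every $R$. By Lemma~\ref{lem:ring2}, $|F|\le c/n$ on $Q_0$, and $F=f-G$ on $K$.
\end{proof}

Now expand $f\in B_\tau(K)$ by Theorem~\ref{thm:W}.
Keep the $n$ largest terms and apply Proposition~\ref{prop:1n} to the rest. This gives
\begin{equation}\label{tail}
E_{2n}(f)\le\frac cn\sum_{j>n}\lambda_j^*\le cn^{-1/\tau}\|\lambda\|_{\ell^\tau}.
\end{equation}
Together with $E_1(f)\le\|f\|\le\|\lambda\|_{\ell^\tau}$, this proves Theorem~\ref{thm:J}. \qed

\subsection{Proof of Theorem~\ref{thm:B}}

We may assume that $\|G\|=1$.
Suppose first that $G$ is not constant, and put
\[
g:=1/G,\qquad\delta(z):=\dist(z,\{|G|\le1\})\le\rho(z).
\]
On $\{\delta>0\}$ the function $g$ is holomorphic and $|g|<1$. Hence $t(z):=\delta(z)|g'(z)|\le1$ there.
The next lemma is the heart of the matter.

\begin{lem}\label{lem:koebe}
Let $\Omega:=\{z\in\CC:|g(z)|\le2/3\}$. Then
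$\int_\Omega t^\tau\delta^{-2}\,dA\le cn$, where $dA$ is the area measure.
\end{lem}

\begin{proof}
Let $Z$ consist of $\infty$ and the critical points of $g$ on the Riemann sphere.
Let $\nu(a)$ be the local degree of $g$ at $a$.
The Riemann--Hurwitz formula gives $\sum_a(\nu(a)-1)\le2n-2$, and so $\sum_{a\in Z}\nu(a)\le4n$.

Take $z\in\Omega\setminus Z$ and $w:=g(z)$.
Let $s\le1/3$ be the largest radius for which $g$ has a holomorphic inverse branch
$h:B(w,s)\to\CC$ with $h(w)=z$.
The map $h$ is univalent, and $|g|<1$ on its image.
By Koebe's theorem the image contains the disc with center $z$ and radius $s/(4|g'(z)|)$.
Therefore
\begin{equation}\label{koebe}
s\le4t(z).
\end{equation}

Suppose that $t(z)\le\eps<1/12$, so that $s<1/3$.
The branch $h$ has a limit on the sphere at every boundary point of $B(w,s)$,
since its cluster set there is connected and lies in a finite fiber of $g$.
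If none of these limits were in $Z$, then $h$ would extend to a larger disc.
So there is $a\in Z$ with $|g(a)-w|=s\le4\eps$ such that the segment $[w,g(a))$ lifts to a path
that starts at $z$, avoids $Z$, and tends to $a$.
For given $w$ and $a$ there are at most $\nu(a)$ such lifts.
Consequently, the number of points $z\in\Omega\setminus Z$ with $g(z)=w$ and $t(z)\le\eps$ is at most
\[
\sum_{a\in Z,\ |g(a)-w|\le4\eps}\nu(a).
\]
Integrating with respect to $w$ and changing variables, we obtain
\begin{equation}\label{area}
\int_{\Omega\cap\{t\le\eps\}}|g'|^2\,dA\le cn\eps^2 .
\end{equation}
This holds also for $\eps\ge1/12$, because $\int_\Omega|g'|^2\,dA\le\pi n$.
Finally, $t^\tau\delta^{-2}=t^{\tau-2}|g'|^2$.
By \eqref{area}, the set where $2^{-i-1}<t\le2^{-i}$ contributes at most $cn2^{-i\tau}$ to the integral.
Summation over $i\ge0$ completes the proof.
\end{proof}

Fix $\Phi\in C_c^\infty(\{|w|<3\})$ with $\Phi(w)=w$ for $|w|\le2$, and put $F:=\chi_0\cdot\Phi(G)$.
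Then $F\in C_c^\infty(\CC)$ and $F=G$ near $K$. Hence
\begin{equation}\label{rep}
G=\Gamma*\mu\ \hbox{ near }K,\qquad\mu:=\big(\Phi(G)\,L\chi_0+\chi_0\,L(\Phi(G))\big)\,dA .
\end{equation}
The first part of $\mu$ has a bounded density and is carried by $\{1\le\rho\le2\}$.
By Lemma~\ref{lem:disc} it contributes at most $c$ to $\|\lambda\|_{\ell^\tau}$.
If $G$ is constant, this is all of $\mu$ and we are done.

The second part is carried by $\{2\le|G|\le3\}$, and its density is at most $c|g'|$.
By the Whitney covering lemma, $\{|g|\le1/2\}$ is covered by discs $D_i=B(z_i,\delta(z_i)/8)$, $|g(z_i)|\le1/2$,
whose doubles $2D_i$ have bounded overlap.
The Schwarz--Pick lemma in $B(z_i,\delta(z_i))$ shows that $2D_i\subset\Omega$.
Split the second part of $\mu$ into measures $\mu_i$ carried by $D_i$. Then
\[
\Lambda_i:=\delta(z_i)^{-1}\|\mu_i\|_1\le c\,\delta(z_i)\sup_{D_i}|g'|\le c .
\]
Since $|g'|^\tau$ is subharmonic, $\Lambda_i^\tau\le c\int_{2D_i}t^\tau\delta^{-2}\,dA$.
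Lemma~\ref{lem:koebe} now gives $\sum\Lambda_i^\tau\le cn$.
As $\rho\ge7\delta(z_i)/8$ on $D_i$, Lemma~\ref{lem:disc} applies to each $\mu_i$ and yields the required expansion.
The last assertion follows from Theorem~\ref{thm:W}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:K}]
The measure in \eqref{rep} has compact support disjoint from $K$,
and the case $\tau=1$ above gives $\int\rho^{-1}d|\mu|\le cn\|G\|$.
It remains to note that $G(T)=\int(T-y)^{-1}d\mu(y)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:N}\,(a)}

We use propagation of smallness (see \cite{LM}).
If $V$ is harmonic in $B(x,4r)$ and $Y\subset B(x,r)$ has measure $\ge c_0r^d/2$, then
\begin{equation}\label{small}
\sup_{B(x,2r)}|V|\le c\Big(\sup_{B(x,4r)}|V|\Big)^\theta\Big(\sup_Y|V|\Big)^{1-\theta},
\end{equation}
where $c$ and $\theta\in(0,1)$ depend only on $d$ and $c_0$.
Fix $p\ge1$ with $17^{d/p}\theta<1$, and put $\beta_0:=p+1$.

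Let $\eps=1$ and $N:=1+N(G,1)$.
By Theorem~\ref{thm:W} it suffices to find a jet of $G$ with $e_\xi\le c$ and $\sum e_\xi^\tau\le cN$.
For $\xi\in\cX$ let $J_\xi:=\{j:|y_j-\xi|<8r_\xi\}$ and
\begin{gather*}
G_\xi:=G-\sum_{j\in J_\xi}b_j\Gamma_{y_j},\qquad
H_\xi:=\sum_{j\in J_\xi}|b_j|\,(\rho(y_j)/r_\xi)^{d-2},\\
M_\xi:=\sum_{i\le m}r_\xi^i\sup_{B_\xi}|\nabla^iG_\xi|,\qquad
D_\xi:=r_\xi^m\sup_{B_\xi}|\nabla^mG_\xi|\le M_\xi .
\end{gather*}
On all sufficiently deep levels, $G_\xi=G$ and $M_\xi\le2$.

\emph{Step 1: the nearby poles.}
Let $\psi(t):=t^\tau$ for $t\le1$ and $\psi(t):=\ln^p(et)$ for $t\ge1$.
Since $\psi(t)/t$ is decreasing up to a constant factor, $\psi(\sum t_j)\le c\sum\psi(t_j)$.
An index $j$ belongs to $J_\xi$ for at most $c$ nodes on each level, and only if $8r_\xi>\rho(y_j)$. Hence
\begin{equation}\label{psi}
\sum_\xi\psi(H_\xi)\le c\sum_j\sum_{l\ge0}\psi(8^{-l}|b_j|)\le c\sum_j\ln^{p+1}(e+|b_j|)\le cN .
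\end{equation}
Also $|a_0|\le1+\sum|b_j|$. So $M_{\xi_0}\le c(1+\sum|b_j|)$ and $\ln^p(1+M_{\xi_0})\le cN$.

\emph{Step 2: two recursions.}
The integral of $|G-G_\xi|$ over $B(\xi,r_\xi)$ is at most $cH_\xi r_\xi^d$.
By \eqref{thick} and Chebyshev's inequality, $|G_\xi|\le1+cH_\xi$ on a subset of $K\cap B(\xi,r_\xi)$
of measure $\ge c_0r_\xi^d/2$.
Let $\eta$ be a child of $\xi$. Then $B_\eta\subset B(\xi,3r_\xi/2)$ and $J_\eta\subset J_\xi$,
and $r_\eta^i|\nabla^i(G_\eta-G_\xi)|\le cH_\xi$ on $B_\eta$ for $i\le m$.
Using \eqref{small} and the interior estimates for harmonic functions, we get
\begin{equation}\label{rec}
M_\eta\le cM_\xi^\theta(1+H_\xi)^{1-\theta}+cH_\xi,\qquad D_\eta\le8^{-m}D_\xi+cH_\xi .
\end{equation}

\emph{Step 3: few nodes are bad.}
The first recursion gives $\ln(1+M_\eta)\le\theta\ln(1+M_\xi)+\ln(1+H_\xi)+c_1$ with some $c_1\ge2$.
Put $c_2:=c_1/(1-\theta)$ and $u_\xi:=(\ln(1+M_\xi)-c_2)_+$.
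Then $u$ has finite support, and $u_\eta\le\theta u_\xi+\ln(1+H_\xi)$.
By Minkowski's inequality,
\[
\|u\|_{\ell^p}\le u_{\xi_0}+17^{d/p}\big(\theta\|u\|_{\ell^p}+\|\{\ln(1+H_\xi)\}\|_{\ell^p}\big).
\]
The choice of $p$ and Step 1 give $\sum u_\xi^p\le cN$.
Call $\xi$ \emph{bad} if $M_\xi>M_0:=e^{c_2+1}$.
Bad nodes have $u_\xi\ge1$, so there are at most $cN$ of them.

\emph{Step 4: the remainders.}
Let $\bar D_\xi:=\min\{D_\xi,M_0\}$.
Let $t_\xi:=M_0$ if $\xi$ is bad and $t_\xi:=c\min\{1,H_\xi\}$ otherwise.
The second recursion gives $\bar D_\eta\le8^{-m}\bar D_\xi+t_\xi$.
Iterate this up to the root, raise to the power $\tau$, and sum over $\eta$.
A node has at most $c8^{ld}$ descendants in generation $l$, and $m\tau>d$. Therefore
\begin{equation}\label{sumD}
\sum_\xi\bar D_\xi^\tau\le c+c\sum_\xi t_\xi^\tau\le cN .
\end{equation}

\emph{Step 5: the jet.}
Let $P_\xi:=0$ if $\xi$ is bad, and let $P_\xi$ be the Taylor polynomial of $G_\xi$ at $\xi$ otherwise.
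This is a jet of $G$, and $e_\xi\le c$ for all $\xi$.
Apart from at most $cN$ exceptions, a node $\xi$ has a grandparent $\zeta$ and no bad neighbor.
For such $\xi$ and a neighbor $\eta$, \eqref{grand} gives $J_\eta\subset J_\zeta$.
So on $B_\xi$ the polynomial $P_\eta$ is within $cH_\zeta$ of the Taylor polynomial of $G_\zeta$ at $\eta$,
and hence within $c(H_\zeta+D_\zeta)$ of $G_\zeta$.
Thus $e_\xi\le c(\min\{1,H_\zeta\}+\bar D_\zeta)$.
Now \eqref{psi} and \eqref{sumD} give $\sum e_\xi^\tau\le cN$. \qed

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:N}\,(b)}

Part (c) of Theorem~\ref{thm:main} is the standard consequence of the Jackson and Bernstein estimates
\cite[Chapter~7, Theorem~9.1]{DL}.
Part (b) is the case $q=\tau=1/\alpha$ of part (a), in view of Theorem~\ref{thm:W}.
We prove (a) for both theorems at once.

Let $\alpha>1$ and choose $\tau<1/\alpha$. For a nonincreasing sequence $a$ put
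\[
\tilde a_n:=\Big(\frac1n\sum_{j\le n}a_j^\tau\Big)^{1/\tau}+\frac1n\sum_{j>n}a_j .
\]
The discrete Hardy inequalities give $\|\tilde a\|_{\alpha,q}\le c\|a\|_{\alpha,q}$.

Suppose that $f$ has an expansion \eqref{series}, and let $a:=\lambda^*$ and $\eps:=\tilde a_n$.
The sum $G$ constructed for \eqref{tail} satisfies $\|f-G\|\le c\eps$.
It consists of the $n$ largest terms and of at most $n$ further terms with $\sum|b_j|\le2n\eps$.
Since $\ln^\beta(e+t)\le c(1+t^\tau)\le c(1+t)$, we have $N(G,\eps)\le cn$.
Hence $E_{cn}(f)\le\cE_{cn}(f)\le c\tilde a_n$. Also $\cE_1(f)\le\|f\|\le\sum|\lambda_j|$.
This bounds the approximation norms by $c\|\lambda^*\|_{\alpha,q}$.

Conversely, let $f\ne0$. Put $a_n:=E_n(f)+n^{-1/\tau}\|f\|$, with $\cE_n$ in place of $E_n$ if $d\ge3$,
and assume that $\|a\|_{\alpha,q}<\infty$. Let $\eps_k:=a_{2^k}$ and $\eps_{-1}:=\eps_0$.
Choose $G_k\in\NNN_{2^k}$ with $\|f-G_k\|\le\eps_k$ and, if $d\ge3$, with $N(G_k,\eps_k)\le2^k$. Put $G_{-1}:=0$.
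Then $\|G_k-G_{k-1}\|\le2\eps_{k-1}$.
By Theorem~\ref{thm:B} or Theorem~\ref{thm:N}\,(a), $G_k-G_{k-1}$ has an expansion whose coefficients $\lambda^{(k)}$ satisfy
\[
\|\lambda^{(k)}\|_{\ell^\infty}\le c\eps_{k-1},\qquad\|\lambda^{(k)}\|_{\ell^\tau}^\tau\le c2^k\eps_{k-1}^\tau .
\]
Merge these into one sequence $\lambda$.
Using the first bound for $k>l$ and the second for $k\le l$, we obtain
\[
\lambda^*_{2^l}\le c\eps_l+c\Big(2^{-l}\sum_{k\le l}2^k\eps_{k-1}^\tau\Big)^{1/\tau}\le c\,\tilde a_{2^l}.
\]
Hence $\|\lambda^*\|_{\alpha,q}\le c\|a\|_{\alpha,q}$, which is at most a multiple of the approximation norm.
In particular $\lambda\in\ell^1$, so the merged series converges absolutely, and its sum is $\lim G_k=f$. \qed

\medskip
The first half of this proof applies to every $K$.
Thus for $d=2$ and $\alpha>1$ the errors $E_n$ and $\cE_n$ define the same approximation spaces.
In this sense, nothing is lost in the plane by using well-conditioned partial fractions.

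\begin{rem}\label{rem:neg}\rm
For $d\ge3$, neither the weight nor the thickness can simply be dropped from Theorem~\ref{thm:N}\,(a).

(i) Let $K$ be a ball, rescaled to radius one, and $U_k:=\operatorname{Re}(x_1+ix_2)^k$.
Place alternating charges at the vertices of a large regular $2k$-gon about the origin in the $(x_1,x_2)$-plane
(compare \cite[Remark~4.4.1]{N}).
The leading Taylor term of their potential is a nonzero multiple of $U_k$,
so $U_k$ is a limit in $C^m(K)$ of elements of $\NNN_{2k}$.
We have $\|U_k\|=1$.
For large $k$, $\delta^m|\nabla^mU_k|\ge c$ on the set where $1/k<\delta<2/k$ and $x_3^2+\dots+x_d^2<1/k$.
By \eqref{ballnorm}, $\|U_k\|_{B_\tau(K)}^\tau\ge ck^{d/2}$, which is not $O(k)$.

(ii) Let $K=\{|x|\le1/2,\ |x_1|\le1/T\}$ with $T$ large, $y=(2,0,\dots,0)$, and $G=T(\Gamma_y-\Gamma_{-y})$.
Then $\|G\|\le c$, $N(G,1)\le c\ln^\beta T$, and $\int_K|\nabla G|\ge c$.
Integration over the slices $x_1=\mathrm{const}$ gives $\int_K|\nabla\Gamma_v|\le c/T$ for all $v\notin K$.
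Hence every expansion \eqref{series} of $G$ has $\sum|\lambda_j|\ge cT$,
and no bound independent of $K$ is possible.
\end{rem}

\begin{thebibliography}{99}

\bibitem{CDPX} A. Cohen, R. DeVore, P. Petrushev, H. Xu,
Nonlinear approximation and the space $BV(\RR^2)$, Amer. J. Math. 121 (1999), 587--628.

\bibitem{CR} R. Coifman, R. Rochberg,
Representation theorems for holomorphic and harmonic functions in $L^p$, Ast\'erisque 77 (1980), 11--66.

\bibitem{DL} R. DeVore, G. Lorentz, Constructive Approximation, Springer, Berlin, 1993.

\bibitem{DPY} R. DeVore, P. Petrushev, X. M. Yu,
Nonlinear wavelet approximation in the space $C(\RR^d)$, in: Progress in Approximation Theory, Springer, 1992, 261--283.

\bibitem{Do} \"O. F. Do\u{g}an, Harmonic Besov spaces with small exponents,
Complex Var. Elliptic Equ. 65 (2020), 1051--1075.

\bibitem{Dy1} E. Dyn'kin, Inequalities for rational functions, J. Approx. Theory 91 (1997), 349--367.

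\bibitem{Dy2} E. Dyn'kin, Rational functions in Bergman spaces, Oper. Theory Adv. Appl. 113 (2000), 77--94.

\bibitem{GKU} S. Gerg\"un, H. T. Kaptano\u{g}lu, A. E. \"Ureyen,
Harmonic Besov spaces on the ball, Internat. J. Math. 27 (2016), 1650070.

\bibitem{IP1} K. Ivanov, P. Petrushev,
Highly localized kernels on the sphere induced by Newtonian kernels, arXiv:1808.08637.

\bibitem{IP2} K. Ivanov, P. Petrushev,
Nonlinear $n$-term approximation of harmonic functions from shifts of the Newtonian kernel, arXiv:1808.08641.

\bibitem{IP3} K. Ivanov, P. Petrushev,
Nonlinear approximation of harmonic functions from shifts of the Newtonian kernel in BMO, arXiv:2502.14680.

\bibitem{JW} A. Jonsson, H. Wallin, Function spaces on subsets of $\RR^n$, Math. Rep. 2 (1984), no.~1.

\bibitem{LM} A. Logunov, E. Malinnikova,
Quantitative propagation of smallness for solutions of elliptic equations, Proc. ICM 2018, Vol.~III, 2391--2411.

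\bibitem{N} M. Nielsen, Failure of isotropic Bernstein inequalities for Gaussian and rational kernels, arXiv:2612.06542.

\bibitem{Pek1} A. A. Pekarskii,
Inequalities of Bernstein type for derivatives of rational functions, and inverse theorems of rational approximation,
Mat. Sb. 124(166) (1984), 571--588.

\bibitem{Pek2} A. A. Pekarskii,
Tchebycheff rational approximation in the disk, on the circle, and on a closed interval, Mat. Sb. 133(175) (1987), 86--102.

\bibitem{Pek3} A. A. Pekarskii,
Bernstein-type inequalities for the derivatives of rational functions in $L_p$-spaces, $0<p<1$, on Lavrent'ev curves,
St. Petersburg Math. J. 16 (2005), 541--560.

\bibitem{Pel1} V. V. Peller, Hankel Operators and Their Applications, Springer, New York, 2003.

\bibitem{Pel2} V. V. Peller, Rational approximation and smoothness of functions,
Zap. Nauchn. Sem. LOMI 107 (1982), 150--159.

\bibitem{Se} S. Semmes, Trace ideal criteria for Hankel operators, and applications to Besov spaces,
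Integral Equations Operator Theory 7 (1984), 241--281.

\bibitem{TT} K.-C. Toh, L. N. Trefethen, The Kreiss matrix theorem on a general complex domain,
SIAM J. Matrix Anal. Appl. 21 (1999), 145--165.

\bibitem{VK} A. L. Vol'berg, S. V. Konyagin, On measures with the doubling condition,
Math. USSR-Izv. 30 (1988), 629--638.

\bibitem{W} J. Wolff, Sur les s\'eries $\sum A_k/(z-\alpha_k)$, C. R. Acad. Sci. Paris 173 (1921), 1327--1328.

\end{thebibliography}

\end{document}
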